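# Weyl laws for the resonances of almost every obstacle

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We study the resonances near the real axis of an obstacle of arbitrary shape in $\mathbb R^n$, $n\ge2$. The parity of $n$ plays no role. An *obstacle* is the closure $\mathcal O$ of a non-empty bounded open set with $C^\infty$ boundary, such that $\Omega=\mathbb R^n\setminus\mathcal O$ is connected. Let $P$ be the Dirichlet Laplacian on $\Omega$. The resolvent $(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}\lambda>0$ across $(0,\infty)$, and its poles are the *resonances*. Counting with multiplicity, we put
$$N(r,Y)=\#\{\text{resonances }\lambda:\ 1\le\operatorname{Re}\lambda\le r,\ -Y\le\operatorname{Im}\lambda<0\}.$$

Two subsets of $\Omega\times\mathbb S^{n-1}$ will appear. The *trapped set* $\mathcal K$ consists of the points whose billiard trajectory is bounded. The set of *chords* $\mathcal C$ consists of the $(x,\omega)$ for which both half-lines $x\pm\mathbb R_+\omega$ meet $\mathcal O$. We write $|\cdot|$ for the measure $dx\,d\omega$. The corresponding Weyl constants are
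$$W(\mathcal K)=\frac{|\mathcal K|}{n(2\pi)^n}\ \le\ W(\mathcal C)=\frac{|\mathcal C|}{n(2\pi)^n}.$$

Melrose [M1] in odd dimensions and Vodev [V] in even dimensions proved that
$$N(r,r)=O(r^n).\tag{1.1}$$
In thin cones, Sjöstrand–Zworski [SZ1] bounded the constant in terms of the convex hull of $\mathcal O$. Stefanov [St2] obtained an upper bound in terms of $|\mathcal K|$ for resonances which are closer to the axis than a high power of $1/|\lambda|$.

Lower bounds are much weaker. The Poisson formula was extended to even dimensions by Zworski [Z], after the local trace formula of Sjöstrand [S1]. Together with the argument of [SZ2] it gives
$$N(r,\varepsilon\log r)\ge r/C_\varepsilon$$
when there is a non-degenerate closed trajectory whose period no other trajectory shares. The order $r^n$ has been reached near the axis using a positive measure of periodic rays [PZ], or very accurate quasimodes [TZ], [St1]. A general trapped set provides neither. Christiansen's sharp lower bound in even dimensions [C] does not locate the resonances near the axis. Asymptotics are known for the ball [St3] and for the first bands of certain strictly convex obstacles [SZ3].

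For potentials, asymptotics are known in generic settings; see [DV], [Cu]. The closest earlier result is due to Sjöstrand [S2]. He proved a Weyl law, with high probability, for semiclassical potentials supported in a strictly convex set and subject to an $h$-dependent random perturbation. He also asked for almost sure statements at high energy.

We prove two almost sure Weyl laws for obstacles. Fix any obstacle $\mathcal O_0$, with boundary $\Gamma$ and outer normal $\nu$. Choose $t_0$ so that $(y,t)\mapsto y+t\nu(y)$ embeds $\Gamma\times[-2t_0,2t_0]$. For $|q|<2t_0$, let $\mathcal O_q$ be the deformation of $\mathcal O_0$ bounded by $\{y+q(y)\nu(y)\}$. We take
$$q=q_0+\sum_{j\ge1}a_jX_j\phi_j,\qquad e^{-m(j)}\le a_j=O(j^{-\infty}).\tag{1.2}$$
Here $q_0\in C^\infty(\Gamma;\mathbb R)$ is arbitrary, and $\phi_j$ is a real orthonormal basis of eigenfunctions of $\Delta_\Gamma$, in the usual order. The $X_j$ are independent standard Gaussians. The function $m$ is positive and non-decreasing, and
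$$m(r)\ge\log r,\qquad m(r^2)\le Cm(r).$$
In particular $m(r)\le(\log r)^C$ for large $r$. The law of $q$ is a Gaussian measure of full support on $C^\infty(\Gamma)$. "Almost surely" will refer to $\mathcal O=\mathcal O_q$ on the event $\{\max|q|<t_0\}$.

**Theorem 1.** (a) *For every obstacle and every $A>0$,*
$$\limsup_{r\to\infty}r^{-n}N(r,A\log r)\le W(\mathcal K).$$
(b) *There is a function $\kappa(r)\to\infty$, depending only on $\mathcal O_0$ and $t_0$, with the following property. If $m(r)\le\kappa(r)\log r$ for large $r$, then almost surely, for every $A>0$,*
$$N(r,A\log r)=\big(W(\mathcal K)+o(1)\big)r^n.$$

The hypothesis holds for $a_j=e^{-m(j)}$ whenever $m(r)/\log r$ tends to infinity slowly enough. Nothing is assumed about the dynamics on $\mathcal K$. Just below the logarithmic regions a second law takes over, and it does not involve the billiard flow.

**Theorem 2.** (a) *For every obstacle,*
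$$\lim_{\vartheta\to0+}\limsup_{r\to\infty}r^{-n}N(r,\vartheta r)\le W(\mathcal C).$$
(b) *For any $m$ as above, almost surely*
$$N(r,Y(r))=\big(W(\mathcal C)+o(1)\big)r^n$$
*for every function $Y$ with $Y(r)/m(r)\to\infty$ and $Y(r)/r\to0$.*

Theorem 2(b) is false for some obstacles, as explained in Sect. 4. We do not know whether Theorem 1(b) holds for all obstacles, and our $\kappa$ is not explicit.

The use of small random perturbations to bound determinants from below goes back to Śniady [Sn] and Hager–Sjöstrand [HS]; see also [BS] and [S2]. Lemma 2 below is a version of the two-site estimate of Aizenman–Molchanov [AM]. The main new step concerns Theorem 1(b). At a small distance from the real axis, classical propagation controls all but a small fraction of the singular values of the scattering matrix. Subharmonicity carries this control to distance $\log r$, and randomness is needed only for the remaining singular values.

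## 2. Proof of the Weyl law in logarithmic regions

We write $d=n-1$ and $\lambda=k+i\mu$, with $k\ge1$ and $\mu\ge0$. Singular values, in decreasing order, are denoted by $\mathsf s_j$.

### 2.1. The scattering determinant

For $f\in L^2(\mathbb S^d)$ put
$$Ef(x)=\int e^{i\lambda\langle x,\omega\rangle}f(\omega)\,d\omega,\qquad Jf(\omega)=f(-\omega).$$
For $\mu>0$ and $v\in H^1_{\rm loc}$, let $\tilde v\in H^1(\mathbb R^n)$ be equal to $v$ on $\mathcal O$ and solve $(\Delta+\lambda^2)\tilde v=0$ in $\Omega$. Define the symmetric bilinear form
$$b(v,v')=\int_{\mathbb R^n}(\nabla\tilde v\cdot\nabla\tilde v'-\lambda^2\tilde v\tilde v')\,dx.$$
If $v=Ef$, then $v-\tilde v$ is the total field with incident wave $v$. Let $g_v$ be its normal derivative on $\partial\mathcal O$. Then
$$(-\Delta-\lambda^2)\tilde v=g_v\,\delta_{\partial\mathcal O},\qquad b(v,v')=\int_{\partial\mathcal O}g_vv'.\tag{2.1}$$
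The usual formula for the scattering matrix $S=S(\lambda)$, see [T, Ch. 9], becomes
$$\int (Sf)\,Jf'=\int f\,Jf'+c_n\lambda^{n-2}\,b(Ef,Ef'),\qquad c_n\ne0.\tag{2.2}$$

We use the following known facts. The family $S$ is holomorphic for $k>0$, $\mu\ge0$, and is unitary for $\mu=0$. The zeros $k_j+i\mu_j$ of $s=\det S$ in this quadrant are the complex conjugates of the resonances, with multiplicities [Z, Sect. 2], [CH]. The scattering phase satisfies [M2], [R]
$$\sigma(k)=\frac1{2\pi i}\log s(k)=-\frac{V}{n(2\pi)^n}k^n+o(k^n),\qquad V=|\mathcal O\times\mathbb S^d|.\tag{2.3}$$
We put $u=\log|s|$.

Let $\mathcal O'$ be a bounded neighbourhood of $\mathcal O$. By the spectral theorem, $b$ is bounded on $H^1(\mathcal O')$ by $C|\lambda|^C(1+\mu^{-1})$. Suppose that $f=\sum_\beta f_\beta\int ff'_\beta$ is a frame expansion in $L^2(\mathbb S^d)$. Expanding $\det S$ in principal minors and applying Hadamard's inequality gives
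$$u\le\sum_\beta\log\Big(1+C|\lambda|^C(1+\mu^{-1})\|Ef_\beta\|_{H^1(\mathcal O')}\|EJf'_\beta\|_{H^1(\mathcal O')}\Big).\tag{2.4}$$

A normalized spherical harmonic $f$ of degree $\ell$ is orthogonal to polynomials of lower degree. Hence $\|Ef\|_{H^1(\mathcal O')}\le Ce^{C|\lambda|-\ell}$, and so
$$\log\|S\|\le C(|\lambda|+\log^+\mu^{-1}),\qquad u\le C(|\lambda|+\log^+\mu^{-1})^n.$$
Both left-hand sides are subharmonic and vanish on the real axis. Comparison with their Poisson integrals in the half-disc of centre $k$ and radius $k/2$ gives
$$\|S(\lambda)\|\le e^{C_0\mu},\qquad u(\lambda)\le C\mu k^d,\qquad k\ge2,\quad 0\le\mu\le k/4.\tag{2.5}$$

Given $B$, let $\Pi$ be the projection onto the space $\mathcal H$ of harmonics of degree at most $C_Br$, and let $D=\dim\mathcal H\asymp r^d$. For $C_B$ large, the same estimate on $Ef$ gives
$$\|S-(\Pi S\Pi+I-\Pi)\|_{\rm tr}\le e^{-Br}(1+\mu^{-1}),\qquad|\lambda|\le2r.\tag{2.6}$$
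The constants in (2.5) and (2.6) depend only on a ball containing $\mathcal O$.

### 2.2. Counting zeros

Fix $\chi\in C_c^\infty((0,3/2);[0,1])$ with $\chi''\ge-c^2\chi$ for some $c>0$. This holds if $\chi$ is positive on an open interval, zero outside it, and convex near its ends. Put
$$\bar w(\mu)=\int\chi(k/r)\,w(k+i\mu)\,dk,\qquad\mathcal I=(2\pi)^{-d}\int\chi(k/r)k^d\,dk.$$
We consider only $\mu\le\vartheta_0r$, where $\vartheta_0$ is small depending on $\chi$.

**Lemma 1.** *If $w\le0$ is subharmonic, then $\bar w(\mu)/\sinh(c\mu/r)$ is non-decreasing for $\mu>0$.*

*Proof.* We have $\bar w''\ge-r^{-2}\int\chi''w\,dk\ge(c/r)^2\bar w$. On $[\eta,\mu]$, the maximum principle bounds $\bar w$ by the solution of $y''=(c/r)^2y$ with $y(\eta)=0$ and $y(\mu)=\bar w(\mu)$. Let $\eta\to0$. ∎

On the real axis $\partial_\mu u=-2\pi\sigma'$. Apply the lemma to $u-C\operatorname{Im}\lambda^n$, which is non-positive by (2.5). With (2.3) this gives $\int\chi|u(k+i\mu)|\,dk\le C\mu r^n$. The same bound holds for a cut-off with larger support. Now
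$$\bar u''=2\pi\sum_j\chi(k_j/r)\delta_{\mu_j}-r^{-2}\int\chi''u\,dk,$$
so Taylor's formula and (2.3) give
$$2\pi\sum_j\chi\Big(\frac{k_j}r\Big)\Big(1-\frac{\mu_j}Y\Big)_+=\frac{\bar u(Y)}Y-V\mathcal I+o(r^n)+O(Y^2r^{n-2}).\tag{2.7}$$

If $\operatorname{supp}\chi\subset(0,1)$, the sum is at most $N(r,Y)$. If $\chi=1$ on $[\delta,1]$ and $Y\le\delta r$, it is at least $(1-\varepsilon)N(r,\varepsilon Y)-C(\delta r)^n$, by (1.1). As $\chi$ approaches the indicator function of $[0,1]$, the number $r^{-n}\mathcal I/2\pi$ approaches $1/(n(2\pi)^n)$. The theorems therefore reduce to comparing $\bar u(Y)/Y$ with $(V+|\mathcal K|)\mathcal I$ and with $(V+|\mathcal C|)\mathcal I$.

### 2.3. The effect of the random perturbation

Let $T=EJE^t$ be the operator on $L^2(\mathcal O)$ with kernel $\int e^{i\lambda\langle x-y,\omega\rangle}d\omega$, and put
$$\Phi(\lambda)=\sum_j\log^+\mathsf s_j(T).$$

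**Proposition 1.** *Almost surely there is a constant $C$ such that*
$$\|S(\lambda)^{-1}\|\le e^{C(m(k)+\mu)},\qquad u(\lambda)\ge\Phi(\lambda)-Cm(k)k^d\tag{2.8}$$
*for all $\lambda$ with $1\le\mu\le k/4$, outside a set $\mathcal B$ with $\iint_{\mathcal B}k^{2n+2}dk\,d\mu<\infty$.*

The probabilistic input is the following lemma.

**Lemma 2.** *Let $Z_0$ be a complex symmetric matrix. Let $w_1,\dots,w_M$ be complex vectors with $\sum|w_i^tx|^2\ge a|x|^2$ for all $x$, where $a>0$. Let $Z_\xi=Z_0+\sum\xi_iw_iw_i^t$, with $\xi_i$ independent standard Gaussians. Then*
$$\mathbb P\big(\|Z_\xi^{-1}\|>2Mt/a\big)\le M^2/t.$$

*Proof.* The polynomial $\mathcal D=\det Z_\xi$ is affine in each $\xi_i$. It is non-zero, since its top coefficients are the squares of the maximal minors of $(w_1,\dots,w_M)$.

For any polynomial $F$ affine in $\xi_i$, the event $|\partial_iF|>t|F|$ confines $\xi_i$ to an interval of length $2/t$. Its probability is thus at most $1/t$. Apply this to $\mathcal D$ and to the $\partial_j\mathcal D$. Outside an event of probability $M^2/t$, the symmetric matrix $G_{ij}=w_i^tZ_\xi^{-1}w_j$ satisfies
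$$|G_{ii}|=|\partial_i\mathcal D/\mathcal D|\le t,\qquad|G_{ii}G_{jj}-G_{ij}^2|=|\partial_i\partial_j\mathcal D/\mathcal D|\le t^2.$$
Hence $\|G\|\le2Mt$. The hypothesis on the $w_i$ gives $\|Z_\xi^{-1}\|\le\|G\|/a$. ∎

*Proof of Proposition 1.* Fix $n_0$ large, depending only on $n$, and put
$$\mathcal Q_R=\{q\in C^\infty(\Gamma):\ |q|\le\tfrac32t_0,\ \|q\|_{C^{n_0}}\le R\}.$$
Fix $\lambda$ with $k$ large. We show that the probability that $|q|<t_0$, $\|q\|_{C^{n_0}}\le R-1$ and (2.8) fails is at most $k^{-2n-5}$, with $C$ depending on $R$. Fubini's theorem then gives the proposition. We take $\mathcal H$ as in (2.6), with $r=k$ and $B$ large.

*Step 1: a Markov inequality.* Let $q\in\mathcal Q_R$, $f\in\mathcal H$ and $v=Ef$, and write $\|v\|=\|v\|_{L^2(\mathcal O_q)}$. We claim that
$$|\partial^\gamma v(x)|\le k^C\|v\|\quad\text{for }|\gamma|\le n_0,\ \operatorname{dist}(x,\mathcal O_q)\le k^{-5}.\tag{2.9}$$
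All the $\mathcal O_q$ contain a fixed ball, whose centre we take as the origin. Separation of variables in $|x|\le1/|\lambda|$ and the power series of the Bessel functions give $\|v\|\ge e^{-Ck\log k}\|f\|$. Consequently $v$ differs from its Taylor polynomial $F$ of degree $\lfloor k^2\rfloor$ by $O(e^{-k})\|v\|$, in $C^{n_0}$ on bounded sets.

The set $\mathcal O_q$ is a union of balls of a fixed radius. On each of them Markov's inequality [K] gives $\|\nabla F\|_\infty\le Ck^4\|F\|_\infty$. This implies $\|F\|_\infty\le k^C\|F\|_{L^2}$. Iterating the inequality and using Taylor's formula gives (2.9).

*Step 2: variation of the boundary.* Let $j_q>0$ be the Jacobian of $(y,t)\mapsto y+t\nu(y)$ at $t=q(y)$, and put
$$G_v(y)=j_q(y)^{1/2}g_v(y+q(y)\nu(y)).$$
For $\mu\ge1$ the resolvents of $P$ and of $-\Delta$ have norm at most $1$. Elliptic regularity, (2.9) and (2.1) therefore give
$$\|G_v\|_{C^{2d}}\le k^C\|v\|,\qquad\|v\|\le k^C\|G_v\|_\infty.\tag{2.10}$$
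Hence we can fix a net $y_1,\dots,y_M\in\Gamma$, with $M\le k^C$ and independent of $q\in\mathcal Q_R$, such that
$$\|v\|^2\le k^C\sum_i|G_v(y_i)|^2.\tag{2.11}$$

For $\|q'\|_{C^{n_0}}\le k^{-5}$ and $v,v'\in E\mathcal H$ we have Hadamard's variational formula
$$b_{q+q'}(v,v')=b_q(v,v')+\int_\Gamma q'G_vG_{v'}+O\big(k^C\|q'\|_{C^{n_0}}^2\big)\|v\|\|v'\|.\tag{2.12}$$
To verify it, pull back the problem for $\mathcal O_{q+tq'}$ by a diffeomorphism which moves points along the normals of $\Gamma$, affinely in $t$. The coefficients become smooth in $t$, and the inverse of the boundary problem is $O(k^C)$ in Sobolev norms. This bounds the second $t$-derivative as stated.

For the first derivative, let $U$ and $U'$ be the total fields. The derivative $\dot U$ is a decaying solution. Its boundary value is $-\varrho g_v$, where $\varrho$ is the normal velocity of the boundary. Write $b(v,v')$ as the Wronskian of $U$ and $v'$ over a fixed large sphere, and differentiate. We may then replace $v'$ by $U'$, since two decaying solutions have zero Wronskian. Green's formula gives $\dot b=\int_{\partial\mathcal O_q}\varrho\,g_vg_{v'}$, which is the integral in (2.12).

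*Step 3: splitting the measure.* Let $\Lambda=\lceil k^{C_1}\rceil$ and $\epsilon=e^{-m(\Lambda)}\Lambda^{-C_2}$. We choose first $C_1$ and then $C_2$ large. Put $\delta_i=\sum_{j\le\Lambda}\phi_j(y_i)\phi_j$. Then
$$\|\delta_i\|_{C^{n_0}}\le\Lambda^C,\qquad\Big|\int_\Gamma\delta_iF-F(y_i)\Big|\le C\Lambda^{-1}\|F\|_{C^{2d}}.$$
For $C_2$ large, the covariance of $q'=\epsilon\sum\xi_i\delta_i$ is dominated by that of $q$. We may therefore realize $q$ as $q^\flat+q'$, where the $\xi_i$ are independent standard Gaussians, independent of $q^\flat$. Outside an event of probability $O(k^{-\infty})$ we have $\max|\xi_i|\le k$, and then $\|q'\|_{C^{n_0}}\le k^{-5}$. So it is enough to condition on $q^\flat\in\mathcal Q_R$.

Choose coordinates $\mathsf M:\mathcal H\to\mathbb C^D$ with $|\mathsf Mf|=\|Ef\|_{L^2(\mathcal O_{q^\flat})}$. The form (2.2) for $\mathcal O_q$ then has a symmetric matrix $Z=\mathbf J+\mathbf B$. Here $\mathbf J$ comes from the first term of (2.2), and $\|\mathbf B\|\le k^C$. By (2.12) and (2.10),
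$$Z=Z_0+\sum_i\xi_iw_iw_i^t+Z_1,\qquad\|Z_1\|\le\epsilon k^C(\Lambda^{-1}+\epsilon\Lambda^C).$$
The matrix $Z_0$ depends only on $q^\flat$, and $w_i^t\mathsf Mf=(c_n\lambda^{n-2}\epsilon)^{1/2}G_{Ef}(y_i)$.

By (2.11) and Lemma 2, $\|(Z-Z_1)^{-1}\|\le k^C/\epsilon$ outside an event of probability $k^{-2n-6}$. The exponents $C$ here do not depend on $C_1$ or $C_2$. For large $C_1$ and $C_2$ we can thus absorb $Z_1$, and obtain
$$\|Z^{-1}\|\le 2k^C/\epsilon\le e^{Cm(k)}.$$

*Step 4: conclusion.* We have $J\Pi S\Pi=\mathsf M^tZ\mathsf M$ and $\mathbf J^{-1}=\mathsf MJ\mathsf M^t$. Hence, on $\mathcal H$,
$$(\Pi S\Pi)^{-1}=I-J\mathsf M^t(\mathbf B-\mathbf BZ^{-1}\mathbf B)\mathsf M.$$
Also $\|\mathsf M\|\le Ce^{C\mu}$, with $C$ independent of $B$. With (2.6), this proves the first bound in (2.8). It also shows that $u=\log|\det Z/\det\mathbf J|+O(1)$. Next,
$$\mathsf s_j(Z)\ge\max\big(e^{-Cm(k)},\,\mathsf s_j(\mathbf J)-k^C\big)\ge e^{-C'm(k)}\max(1,\mathsf s_j(\mathbf J)).$$
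It follows that $u\ge\sum\log^+\mathsf s_j(\mathbf J^{-1})-Cm(k)k^d$.

The $\mathsf s_j(\mathbf J^{-1})$ are the non-zero singular values of $E\Pi JE^t$ on $L^2(\mathcal O_{q^\flat})$. By (2.9), passing to $\mathcal O_q$ increases them by at most a factor $k^C$. Removing $\Pi$ changes the operator by $O(e^{-k})$ in trace norm. This proves the second bound. ∎

We record how $\mathcal B$ will be avoided. Let $2\le\mu\le k^{2/3}$, with $k$ large. The disc of radius $1/8$ about $\lambda$ contains a point outside $\mathcal B$, and there $u\ge-Ck^n$. Since $u$ is subharmonic and $u\le Ck^n$, its $L^2$ norm on that disc is $O(k^n)$. By the Cauchy–Schwarz inequality, for large $r$ every interval $[Y_0,2Y_0]\subset[2,r^{1/2}]$ contains a height $Y$ with
$$\int\chi(k/r)\,\mathbf 1_{\mathcal B}(k+iY)\,\big(r^n+|u(k+iY)|\big)\,dk\le1.\tag{2.13}$$
We call such a height *good*.

### 2.4. Wave packets and sojourn times

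Oriented lines are written $z=(\theta,p)$, with $\theta\in\mathbb S^d$ and $p\perp\theta$. They carry the measure $dz=d\theta\,dp$. Let $\gamma$ be the billiard trajectory with $\gamma(t)=p+t\theta$ for $t\ll0$. We call $z$ *regular* if $\gamma$ meets $\partial\mathcal O$ finitely often, always transversally. In that case
$$\gamma(t)=p'+(t-\tau(z))\theta'\quad\text{for }t\gg0,\qquad p'\perp\theta',$$
which defines the sojourn time $\tau(z)$.

Almost every line is regular, and $z\mapsto(\theta',p')$ preserves $dz$. Almost every point of $(\Omega\times\mathbb S^d)\setminus\mathcal K$ lies on a regular trajectory. For these facts see [PS]; they need only finitely many derivatives of the boundary.

Let $\mathcal O\subset\{|x|<R_0\}$. A trajectory with $|p|<R_0$ spends the time $\tau+(R_0^2-|p|^2)^{1/2}+(R_0^2-|p'|^2)^{1/2}$ in this ball. Integrating over $z$ and using Santaló's formula gives
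$$\int\tau(z)\,dz=-(V+|\mathcal K|).\tag{2.14}$$

Fix an even $\varphi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[-1,1]$. Let $e_z$ be the unit vector proportional to $\varphi(k^{1/2}|\omega-\theta|)e^{-ik\langle p,\omega\rangle}$. Plancherel's theorem in $p$ and rotation invariance show that, for $X$ of trace class,
$$\operatorname{tr}X=\alpha_k\int\langle Xe_z,e_z\rangle\,dz,\qquad\alpha_k=(1+o(1))(k/2\pi)^d.\tag{2.15}$$
Suppose that $\mu$ is bounded away from $0$ and $\mu=O(\log k)$. Integration by parts in $Ee_z$ then gives
$$\|(S-I)e_z\|=O\big((k|p|)^{-\infty}\big),\qquad|p|\ge R_0+1.\tag{2.16}$$

**Lemma 3.** *Let $z$ be regular, and let $k\to\infty$.*

(i) *If $\mu\to\infty$ and $\mu=O(\log k)$, then $\limsup\mu^{-1}\log\|S(k+i\mu)e_z\|\le-\tau(z)$.*

(ii) *If $\mu>0$ is fixed, then $\|S(k+i\mu)e_z\|\to e^{-\mu\tau(z)}$. This remains true if the obstacle depends on $k$ and converges in $C^{n_0-1}$. In that case regularity and $\tau$ refer to the limit.*

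*Proof.* Put $h=1/k$ and $\tau=\tau(z)$. Define $g$ by
$$\hat g(k'\omega)=k'^{-d/2}\varphi\big((k'-k)/\sqrt k\big)e_z(\omega).$$
Its semiclassical wave front set is the point $(p,\theta)$. The scattering operator of the wave equation maps the free wave $e^{-it|D_x|}g$ to $e^{-it|D_x|}g_+$, where $\hat g_+(k'\,\cdot)=S(k')\hat g(k'\,\cdot)$.

Choose $t_1$ so that $\gamma$ lies outside $\{|x|\le R_0+1\}$ for $|t|\ge t_1$. For $t\le-t_1$ the free wave is $O(h^\infty\langle t\rangle^{-\infty})$ in $|x|\le R_0$, by non-stationary phase. By Duhamel's formula, the corresponding perturbed wave agrees with it at time $-t_1$ modulo $O(h^\infty)$.

We now use the theorem on transversal reflection of singularities; see [H, Sect. 24.2], [PS] or [Ra]. It says that the data at time $t_1$ change by $O(h^N)$, for any $N$, when we apply a microlocal cut-off equal to $1$ near $(\gamma(t_1),\theta')$. For given $N$, the geometric optics construction uses a number of derivatives of the boundary which depends only on $N$ and $n$. The estimate is locally uniform with respect to the boundary in that topology.

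The cut-off data are outgoing, so Duhamel's formula applies again for $t\ge t_1$. We conclude that $g_+$ is microlocalized at $(p'-\tau\theta',\theta')$.

Taking the Fourier transform in $k'$, we can restate this as follows. For every $\varepsilon>0$, the vector-valued function
$$H(k')=e^{-ik'\tau}\varphi\big((k'-k)/\sqrt k\big)S(k')e_z$$
has a Fourier transform which is $O(h^\infty)$ in $L^2$ outside $[-\varepsilon,\varepsilon]$. For varying obstacles we use only $N=1$, which gives $o(1)$ in place of $O(h^\infty)$. We take $n_0$ large enough for this.

Let $\rho$ be a Schwartz function with $\hat\rho=1$ on $[-1,1]$ and $\operatorname{supp}\hat\rho\subset[-2,2]$. Put $H_\varepsilon=\varepsilon\rho(\varepsilon\,\cdot)*H$. Since $\|H(k')\|\le1$, the function $H_\varepsilon$ is entire, and
$$\|H_\varepsilon(\lambda)\|\le Ce^{2\varepsilon\mu},\qquad\|H'_\varepsilon(\lambda)\|\le C\varepsilon e^{2\varepsilon\mu}.$$
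Consider $e^{-i\lambda\tau}S(\lambda)e_z-H_\varepsilon(\lambda)$ in the half-disc of centre $k$ and radius $\sqrt k$. By (2.5) it is $O(e^{C\mu})$. Its $L^2$ norm on the diameter is $O(h^\infty)$, respectively $o(1)$. By the two constants theorem, its value at $k+i\mu$ is $O(h^\infty)$, respectively $o(1)$.

This proves (i), since $\varepsilon$ is arbitrary. For (ii), note that $\|H(k')\|=1$ on $[k,k+1]$. Hence $\|H_\varepsilon(k')\|=1+o(1)$ at some point of that interval. The bound on $H'_\varepsilon$ then gives $\|H_\varepsilon(k+i\mu)\|=1+O(\varepsilon)+o(1)$. ∎

### 2.5. Proof of Theorem 1

Put $V_1=V+|\mathcal K|$.

*The upper bound.* By (2.15) and Jensen's inequality (the Berezin–Lieb argument),
$$u=\tfrac12\operatorname{tr}\log S^*S\le\alpha_k\int\log\|Se_z\|\,dz.$$
Take $Y=(A/\varepsilon)\log r$ and $k\asymp r$. By (2.5) and (2.16) we may apply Fatou's lemma. Lemma 3(i) and (2.14) then give
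$$u(k+iY)\le(V_1+o(1))\,Y(k/2\pi)^d.$$
Part (a) follows from (2.7).

*The choice of $\kappa$.* For fixed $\mu>0$ and $R$ we claim that
$$(k/2\pi)^{-d}\operatorname{tr}(I-S^*S)(k+i\mu)\longrightarrow\int(1-e^{-2\mu\tau(z)})\,dz\tag{2.17}$$
uniformly for $q\in\mathcal Q_R$. Indeed, every sequence in $\mathcal Q_R$ has a subsequence converging in $C^{n_0-1}$. Along it both sides tend to the integral for the limiting obstacle. For the left side this follows from (2.15), (2.16), Lemma 3(ii) and dominated convergence. For the right side it follows from the stability of regular trajectories.

By (2.14), the right side of (2.17) is at most $-2\mu V_1$. A diagonal argument now gives a function $\mu_0=\mu_0(r)\ge1/r$, tending to $0$ and independent of $q$, with the following property. For every smooth $q$ with $|q|<t_0$, all large $r$, and $k\asymp r$,
$$\operatorname{tr}(I-S^*S)(k+i\mu_0)\le-2\mu_0V_1(k/2\pi)^d+C\mu_0^2r^d.\tag{2.18}$$
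We set $\kappa=\mu_0^{-1/4}$.

*The lower bound.* Let $\operatorname{supp}\chi\subset(0,1)$. With $\mathcal H$ as in (2.6), put
$$\Theta(\lambda)=e^{iC_0\lambda}S(\lambda)|_{\mathcal H}.$$
This is a contraction by (2.5). Let $D'=\lceil\mu_0^{1/2}D\rceil$ and
$$F(\lambda)=\sum_{j\le D-D'}\log\mathsf s_j(\Theta)=\log\big\|\wedge^{D-D'}\Theta(\lambda)\big\|.$$
Then $F$ is subharmonic and $F\le0$.

At $\lambda=k+i\mu_0$, the estimates (2.6) and (2.18) give
$$\sum_{j\le D}\big(1-\mathsf s_j(\Theta)^2\big)\le2\mu_0\big(C_0D-V_1(k/2\pi)^d\big)+C\mu_0^2r^d.$$
The terms on the left are non-negative and non-decreasing in $j$, and their sum is $O(\mu_0D)$. Hence $1-\mathsf s_j^2\le C\mu_0^{1/2}$ for $j\le D-D'$. For these $j$ we have $-\log\mathsf s_j\le\frac12(1+C\mu_0^{1/2})(1-\mathsf s_j^2)$. Thus
$$F(k+i\mu_0)/\mu_0\ge V_1(k/2\pi)^d-C_0D-C\mu_0^{1/2}r^d.$$

Choose a good height $Y\in[\frac A2\log r,A\log r]$. Lemma 1 gives
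$$\bar F(Y)/Y\ge V_1\mathcal I-C_0D\int\chi(k/r)\,dk-o(r^n).\tag{2.19}$$
At points $k+iY\notin\mathcal B$, the first bound in (2.8) shows that every singular value of $\Theta$ is at least $e^{-C(m(r)+Y)}$. Together with (2.6) this gives
$$u=\sum_{j\le D}\log\mathsf s_j(\Theta)+C_0DY+O(1)\ge F+C_0DY-CD'(m(r)+Y).$$
We integrate this, using (2.13), (2.19) and $F\le0$. The result is
$$\bar u(Y)/Y\ge V_1\mathcal I-C\mu_0^{1/2}\big(1+m(r)/Y\big)r^n-o(r^n).$$
Since $\mu_0^{1/2}m(r)/Y\le2\mu_0^{1/4}/A\to0$, formula (2.7) gives $\liminf r^{-n}N(r,A\log r)\ge W(\mathcal K)$. With (a), this proves (b). ∎

## 3. Proof of the Weyl law in conic regions

Let $L(z)$ be the length of the convex hull of $\mathcal O\cap z$, with $L(z)=0$ if the intersection is empty. By Fubini's theorem,
$$\int L(z)\,dz=V+|\mathcal C|=:V_2.$$
We shall prove two estimates. For every obstacle and every $\varepsilon>0$ there are $\vartheta_\varepsilon>0$ and $C_\varepsilon$ such that, for large $k$,
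$$u(\lambda)\le(V_2+\varepsilon)\mu(k/2\pi)^d+C_\varepsilon k^d\log k,\qquad1\le\mu\le\vartheta_\varepsilon k,\tag{3.1}$$
$$\Phi(\lambda)\ge(V_2-\varepsilon)\mu(k/2\pi)^d-C_\varepsilon k^d\log k,\qquad1\le\mu\le k^{1/20}.\tag{3.2}$$

These imply Theorem 2. Part (a) follows from (3.1) and (2.7), with $Y$ a small multiple of $r$. It also gives the upper bound in (b). For the lower bound we may decrease $Y(r)$ so that $Y(r)\le r^{1/30}$. At a good height $Y\in[Y(r)/2,Y(r)]$, the estimates (2.8) and (3.2) give
$$\bar u(Y)/Y\ge(V_2-\varepsilon)\mathcal I-C_\varepsilon r^nm(r)/Y-o(r^n).$$
We conclude by (2.7).

In both proofs we use coordinates $x=(x',x_n)$ and $\omega=(\eta,\omega_n)$ whose last axis is a chosen direction $\theta_\alpha$.

### 3.1. Proof of (3.1)

Let $L_\rho$ be the function $L$ for the closed $\rho$-neighbourhood of $\mathcal O$. Then $L_\rho\downarrow L$ as $\rho\to0$. Fix $\rho$ small, and take the open $\rho$-neighbourhood as $\mathcal O'$ in (2.4).

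Let $\delta\ll\rho$. By Vitali's theorem we can cover $\mathbb S^d$ by finitely many open patches $U_\alpha$ with the following properties. The patch $U_\alpha$ is the graph, near $\theta_\alpha$, over a cube of side $\delta_\alpha\le\delta$ centred at $\eta=0$. Moreover $\sum\delta_\alpha^d\le|\mathbb S^d|+\varepsilon$.

There is a $\varsigma\in(0,\delta)$ such that for every $N$ we can find $\chi_\alpha,\chi'_\alpha\in C_c^\infty(U_\alpha)$ with
$$\sum_\alpha\chi_\alpha=1,\qquad\chi'_\alpha\chi_\alpha=\chi_\alpha,\qquad|\partial_\eta^\gamma\chi_\alpha|,\ |\partial_\eta^\gamma\chi'_\alpha|\le(N/\varsigma)^{|\gamma|}\quad(|\gamma|\le N);$$
see [H, Sects. 1.4, 8.4]. We take $N=\lfloor c\rho\varsigma k\rfloor$, with $c$ small and depending only on $n$. Fourier series on the cubes give a frame expansion indexed by $\beta=(\alpha,\xi)$, $\xi\in(2\pi/\delta_\alpha)\mathbb Z^d$, with
$$f_\beta=\chi_\alpha e^{-i\xi\cdot\eta},\qquad f'_\beta=\delta_\alpha^{-d}\chi'_\alpha\omega_ne^{i\xi\cdot\eta}.$$

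For $x\in\mathcal O'$ we have
$$Ef_\beta(x)=\int e^{i(kx'-\xi)\cdot\eta}\chi_\alpha(\eta)\,\frac{e^{-\mu x'\cdot\eta+i\lambda x_n\omega_n}}{\omega_n}\,d\eta.$$
This is at most $Ce^{-\mu x_n+C\delta\mu}$ in modulus.

Suppose that $|kx'-\xi|\ge\rho k$. The fraction in the integrand is holomorphic and $O(e^{C\mu+C\delta\varsigma k})$ in a complex $\varsigma$-neighbourhood of the cube. Integrating by parts $N$ times gives
$$|Ef_\beta(x)|\le Ce^{C\mu+C\delta\varsigma k}\Big(\frac{\rho k}{e\,|kx'-\xi|}\Big)^N\le Ce^{-c'k}\Big(\frac{\rho k}{|kx'-\xi|}\Big)^N,$$
provided that $\delta\ll\rho$ and $\mu\le\vartheta_\varepsilon k$. The same estimates hold for $EJf'_\beta$, with $e^{\mu x_n}$ in place of $e^{-\mu x_n}$. Differentiation in $x$ costs a factor $Ck$.

Let $z_\beta=(\theta_\alpha,\xi/k)$. If $x\in\mathcal O'$ and $|x'-\xi/k|<\rho$, then $(\xi/k,x_n)$ lies in the $2\rho$-neighbourhood of $\mathcal O$. After decreasing $\vartheta_\varepsilon$, it follows that the $\beta$-th term of (2.4) is at most
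$$\mu\big(L_{2\rho}(z_\beta)+C\delta\big)+C_\varepsilon\log k.$$
The terms with $|\xi|>Ck$ contribute $O(1)$ in total.

For lines $z$ in the cell of $z_\beta$ we have $L_{2\rho}(z_\beta)\le L_{3\rho}(z)+C\delta$. Summing over $\beta$ gives
$$u\le\mu(k/2\pi)^d\Big(\int L_{3\rho}\,dz+C\varepsilon+C\delta\Big)+C_\varepsilon k^d\log k.$$
Since $\varepsilon$, $\rho$ and $\delta$ can be taken arbitrarily small, this proves (3.1). ∎

### 3.2. Proof of (3.2)

Fix a small $w>0$. Divide $\mathbb S^d$ into cells $\Sigma_\alpha$ of size $k^{-3/4}$, by projecting radially a regular grid on the faces of a cube. Choose $\theta_\alpha\in\Sigma_\alpha$. Let $\Xi_\alpha$ be the set of $\xi\in(2\pi/w)\mathbb Z^d$ such that $\{\eta:|k\eta-\xi|\le k^{1/8}\}$ lies in the projection of $\Sigma_\alpha$. Then
$$\#\Xi_\alpha=(1+o(1))(wk/2\pi)^d|\Sigma_\alpha|.$$

Tile $\theta_\alpha^\perp$ by cubes $Q$ of side $(1+\varepsilon)w$. Keep those for which $Q\times[t-w,t+w]\subset\mathcal O$ for some $t$. Let $t_Q^-$ and $t_Q^+$ be the least and the greatest such $t$.

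Let $\varphi_Q$ be translates of a real function of Gevrey class $2$, supported in $Q$ and equal to $1$ on the concentric cube of side $w$. Let $\psi$ be of the same class, supported in $[-w,w]$, with $\int\psi=1$. The Fourier transforms of these functions are $O(e^{C|\operatorname{Im}\zeta|-c|\operatorname{Re}\zeta|^{1/2}})$.

For $\beta=(\alpha,Q,\xi)$ with $\xi\in\Xi_\alpha$, put $G_\beta(x')=\varphi_Q(x')e^{i\xi\cdot x'}$ and
$$g_\beta=G_\beta(x')\,\psi(x_n-t_Q^+)\,e^{i\lambda x_n},\qquad g'_\beta=\overline{G_\beta(x')}\,\psi(x_n-t_Q^-)\,e^{-i\lambda x_n}.$$
These functions are supported in $\mathcal O$. There are $K=O(k^d)$ indices $\beta$, and
$$\|g_\beta\|\,\|g'_\beta\|\le Ce^{-\mu(t_Q^+-t_Q^--2w)}.\tag{3.3}$$

Consider the $K\times K$ matrix
$$\mathcal M_{\beta\beta'}=\int g'_{\beta'}\,Tg_\beta\,dx=\int\hat g_\beta(\lambda\omega)\,\hat g'_{\beta'}(-\lambda\omega)\,d\omega.$$
Here
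$$\hat g_\beta(\lambda\omega)=\hat G_\beta(\lambda\eta)\,e^{i\lambda(1-\omega_n)t_Q^+}\,\hat\psi(\lambda(\omega_n-1)),$$
and there is a similar formula for $g'_\beta$. Outside $\Sigma_\alpha$ this is $O(e^{C\mu-ck^{1/16}})=O(k^{-\infty})$. On $\Sigma_\alpha$ the last two factors are $1+O(k^{-1/2})$, and $\mu|\eta|=O(k^{-1/2})$.

Let $G^\alpha=\sum_{Q,\xi}c_\beta G_\beta$. For each of the boundedly many cubes $Q$, expand $e^{\mu\eta\cdot x'}$ in its power series and apply Plancherel's theorem. This shows that, in $L^2(\Sigma_\alpha)$, the functions $\sum_{Q,\xi} c_\beta\hat g_\beta(\lambda\omega)$ and $\sum_{Q,\xi}\bar c_\beta\hat g'_\beta(-\lambda\omega)$ differ from $\hat G^\alpha(k\eta)$ and its conjugate, respectively, by $O(k^{-1/2-d/2})\|G^\alpha\|$. Therefore
$$\operatorname{Re}\sum\mathcal M_{\beta\beta'}c_\beta\bar c_{\beta'}\ge(1-o(1))\Big(\frac{2\pi}k\Big)^d\sum_\alpha\|G^\alpha\|^2-O(k^{-\infty})|c|^2.$$
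By orthogonality on the cubes of side $w$, we have $\sum_\alpha\|G^\alpha\|^2\ge w^d|c|^2$. Hence $|\det\mathcal M|\ge k^{-CK}$. On the other hand,
$$|\det\mathcal M|\le\|\wedge^KT\|\prod_\beta\|g_\beta\|\|g'_\beta\|\le e^{\Phi}\prod_\beta\|g_\beta\|\|g'_\beta\|.$$
With (3.3) this gives
$$\Phi\ge\mu\sum_\beta(t_Q^+-t_Q^--2w)-C_{w,\varepsilon}k^d\log k.$$

Let $L^w$ be the function $L$ for the set $\{x:\operatorname{dist}(x,\Omega)\ge Cw\}$, with $C$ large. The last sum is at least
$$(k/2\pi)^d\Big((1+\varepsilon)^{-d}\int L^w\,dz-Cw-o(1)\Big).$$
By Sard's theorem almost no line is tangent to $\partial\mathcal O$. Hence $L^w\uparrow L$ almost everywhere as $w\to0$. This proves (3.2), and completes the proof of Theorem 2. ∎

## 4. Some applications

The measure in (1.2) has full support, so the obstacles satisfying both Weyl laws are $C^\infty$-dense. For them the resonances determine $|\mathcal K|$ and $|\mathcal C|$. In particular they detect convexity.

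**Theorem 3.** *Almost surely, $\mathcal O$ is convex if and only if $N(r,r^{1/2})=o(r^n)$. If it is not convex, the order in (1.1) is attained in every conic neighbourhood of the real axis.*

*Proof.* If $\mathcal O$ is convex, then $\mathcal C$ is empty. Otherwise some segment joining two interior points of $\mathcal O$ meets $\Omega$. This is an open condition on the segment, so $|\mathcal C|>0$. Now apply Theorem 2. ∎

The constant is explicit. Parametrizing chords by their end points gives
$$|\mathcal C|=\iint\frac{|\langle\nu(x),x-y\rangle|\,|\langle\nu(y),x-y\rangle|}{|x-y|^n}\,dS(x)\,dS(y),$$
where the integral is over ordered pairs of boundary points joined by an open segment in $\Omega$. This applies to the unions of convex bodies considered by Ikawa and in [Z, Sect. 3]. In a fixed strip their resonances obey a fractal upper bound [NSZ]. For almost every such configuration, a Weyl law of order $r^n$ holds at the depths of Theorem 2.

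Theorem 2 is most surprising when there is no trapping. Strictly star-shaped non-convex obstacles form an open set. They are non-trapping, so each has only finitely many resonances in any logarithmic neighbourhood of the real axis. Take $a_j=e^{-m(j)}$ with $m(r)\sim\log r\,\log\log r$. Then almost every such obstacle satisfies
$$N\big(r,(\log r)^{1+\varepsilon}\big)\sim W(\mathcal C)\,r^n,\qquad W(\mathcal C)>0,$$
for every $\varepsilon>0$.

This conclusion cannot hold for all obstacles. Analytic non-trapping obstacles in odd dimensions have no large resonances with $|\operatorname{Im}\lambda|\le c|\lambda|^{1/3}$, by [BLR].
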